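\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
{\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}

\title{On the Riesz--Raikov theorem for non-integer ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The Riesz--Raikov theorem says that if $\theta>1$ is an integer and $f$ is a locally integrable function of period one, then $\frac1N\sum_{n=1}^Nf(\theta^nx)\to\int_0^1f$ almost everywhere. Bourgain extended this to algebraic $\theta$ and square integrable $f$.

We prove that the theorem is false for every transcendental $\theta$. The counterexample can be taken in $\Phi(L)$ whenever $\Phi(t)=o(t\log t)$, and one function serves for a residual set of ratios. On the other hand, the theorem is true for all integrable $f$ when some power of $\theta$ is rational. This decides its validity for all but countably many $\theta$.

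We also show that for every real $\theta>1$ the averages converge if the Fourier series of $f$ converges in $L^2$ at the rate $(\log\log\log n)^{-c}$ with $c>1$.
\end{abstract}

\section{Introduction}\label{secintro}

Below, \emph{periodic} means of period one unless another period is named, and $\mu$ is Lebesgue measure. For periodic functions, integrability and the norm $\|\cdot\|_2$ refer to $[0,1]$. For $\theta>1$ we put
\[
A_N^\theta f(x)=\frac1N\sum_{n=1}^Nf(\theta^nx).
\]

Khinchin asked in 1923 whether $\frac1N\sum_{n\le N}f(nx)$ tends to $\int_0^1f$ almost everywhere when $f$ is the characteristic function of a periodic measurable set. Marstrand \cite{M} showed that it need not. Erd\H os \cite{E1} had already found a lacunary sequence of integers along which the corresponding statement fails. Geometric progressions behave better, by a theorem of Raikov \cite{Ra} and Riesz \cite{Ri}.

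\begin{theorem}\label{thRR}
If $\theta>1$ is an integer and $f$ is periodic and integrable, then
\begin{equation}\label{conv}
\lim_{N\to\infty}A_N^\theta f(x)=\int_0^1f\qquad\text{for almost every }x\in\R.
\end{equation}
\end{theorem}

Riesz observed that this is the ergodic theorem for the map $x\mapsto\theta x$ of the circle. When $\theta$ is not an integer there is no such map. Nevertheless, Bourgain proved the following in \cite{B1}; the rational case is also treated in \cite{B2}.

\begin{theorem}\label{thB}
If $\theta>1$ is algebraic, then \eqref{conv} holds for every periodic square integrable $f$.
\end{theorem}

Multidimensional versions were studied by Lesigne \cite{Le} and Lootgieter \cite{Lo}. Rio \cite{Rio} proved strong laws for a fixed $f$ and almost every $\theta$, with an exceptional set depending on $f$.

\begin{definition}
We call $\theta>1$ a \emph{Raikov number} if \eqref{conv} holds for every periodic integrable $f$.
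\end{definition}

Theorem \ref{thB} assumes more about $f$ than Theorem \ref{thRR}, and it says nothing about transcendental ratios. Thus it leaves the following question open.

\begin{question}\label{q}
Does the Riesz--Raikov theorem extend to every real $\theta>1$? Which numbers are Raikov numbers?
\end{question}

To our knowledge no ratio was known for which the theorem fails, and its validity for all integrable functions was not known even for $\theta=3/2$.

In Section \ref{sectr} we answer the first part of Question \ref{q} in the negative. By Theorem \ref{thtr}, \emph{every Raikov number is algebraic}. In Section \ref{secrat} we prove Theorem \ref{thrat}, according to which every $\theta>1$ with a rational power is a Raikov number.

The counterexample grew out of a construction of Buczolich, Maga and V\'ertesy \cite{BMV}, who prescribed the divergence sets of series $\sum_\lambda f(x+\lambda)$. They test a thin periodic set, a comb, against arithmetic progressions of translates. A progression in exact resonance with the comb keeps its position relative to the teeth. A slightly detuned progression drifts and sweeps out a whole period. Along a geometric progression a detuning $\delta$ is amplified to $\delta\theta^n$. It is therefore invisible up to a time of our choice, and it sweeps out the period afterwards. For transcendental $\theta$ we can prescribe the detunings of any number of combs independently. We choose them so that at a suitable time many partially swept combs overlap at the given point. The use of Kronecker's theorem to produce resonance follows \cite{BM}. The logarithm that we gain is akin to the one in the Blackwell--Dubins converse to the dominated convergence theorem \cite{BD}.

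In Section \ref{secreg} we return to arbitrary ratios. Let $S_nf$ be the $n$th partial sum of the Fourier series of $f$. For lacunary sequences of integers, Erd\H os \cite{E1} proved the strong law under the condition $\|f-S_nf\|_2=O((\log\log n)^{-c})$ with $c>1$, and Matsuyama \cite{Ma} reduced this to $c>1/2$. Erd\H os \cite{E2} asked whether a power of $\log\log\log n$ suffices, and Ho \cite{Ho} recently showed that it does not. By Theorem \ref{threg} it does suffice for every real geometric progression.

Two cases are not decided here. We do not know whether the remaining algebraic numbers are Raikov numbers. Nor do we know whether, for transcendental $\theta$, \eqref{conv} holds for all bounded or all square integrable $f$.

\section{Transcendental ratios}\label{sectr}

We write $\T=\R/\Z$ and call a product of arcs a \emph{box}. We need three classical facts; see \cite{KN}.
\begin{itemize}
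\item[(K)] If $\alpha_1,\dots,\alpha_d$ are linearly independent over $\Q$, then for every $T$ the set $\{(\beta\alpha_1,\dots,\beta\alpha_d):\beta>T\}$ is dense in $\T^d$.
\item[(W1)] If all non-trivial Fourier coefficients of a sequence of probability measures on $\T^d$ tend to zero, then the measures of boxes tend to their volumes, uniformly over all boxes.
\item[(W2)] If $\lambda\ne0$ and $\vartheta>1$, then $(\lambda\vartheta^nx)_{n\ge1}$ is uniformly distributed modulo one for almost every $x$.
\end{itemize}

\begin{theorem}\label{thtr}
Let $\Theta\subset(1,\infty)$ be a countable set of transcendental numbers. Let $\Phi:[0,\infty)\to[0,\infty)$ be non-decreasing, with $\Phi(0)=0$ and $\Phi(t)=o(t\log t)$ as $t\to\infty$. There are a periodic Borel function $f:\R\to[0,\infty)$ and a dense $G_\delta$ subset $\Theta^*\supset\Theta$ of $(1,\infty)$ such that $\int_0^1(f+\Phi(f))<\infty$ and, for every $\theta\in\Theta^*$,
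\begin{equation}\label{div}
\limsup_{N\to\infty}A_N^\theta f(x)=\infty\qquad\text{for almost every }x\in\R.
\end{equation}
\end{theorem}

\begin{remark}
The main step is the next lemma. It provides a set of density $O(1/K)$ which a fixed proportion of the orbits visit, up to some time, with frequency at least of order $(\log K)/K$. Transcendence is used only through the linear independence of the powers of $\theta$.
\end{remark}

For a periodic set $U$, an interval $I$ and an integer $r\ge2$ put
\[
X(\theta,U,I,r)=\Big\{x\in I:\ A_N^\theta\chi_U(x)\ge\frac{r}{16\cdot2^r}\ \text{ for some }N\ge2^r\Big\}.
\]

\begin{lemma}\label{lemcomb}
Suppose that $\theta>1$ is transcendental, $I$ is a non-empty bounded open interval, $r\ge2$ and $K=2^r$. Then there is an open periodic set $U$ such that
\[
\mu(U\cap[0,1])\le\frac7K\qquad\text{and}\qquad\mu(X(\theta,U,I,r))>\frac{\mu(I)}{10}.
\]
\end{lemma}

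\begin{proof}
Put $\eta=1/(8r)$ and $R=\sup_{x\in I}|x|$. Consider the arcs
\[
H_0=(0,\tfrac12),\quad H_1=(\tfrac12,1),\quad H_0'=[\eta,\tfrac12-\eta],\quad H_1'=[\tfrac12+\eta,1-\eta].
\]
A point at distance less than $\eta$ from $H_e'$ belongs to $H_e$. For an integer $0\le k<K$ let $k_0,\dots,k_{r-1}$ be its binary digits, so that $k=\sum k_\ell2^\ell$. Define the cells
\[
C_k=\prod_{\ell=0}^{r-1}H_{k_\ell}\subset\T^r,\qquad C_k'=\prod_{\ell=0}^{r-1}H'_{k_\ell}.
\]
Since $(1-4\eta)^r\ge1/2$, a product of $d\le r$ arcs of length $\frac12-2\eta$ has volume at least $2^{-d-1}$.

For $0\le\omega<K$ and $0\le\ell<r$ let $\tau(\omega,\ell)\in\{1,\dots,K\}$ be the least multiple of $2^\ell$ greater than $\omega$. This will be the stage at which the $\ell$th coordinate of a comb of type $\omega$ begins to drift. If $1\le k<K$ and $k_s=1$, put
\[
\Omega_{k,s}=\{0\le\omega<K:\ \omega_s=0\text{ and }\omega_\ell=k_\ell\text{ for all }\ell>s\}.
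\]
This set has $2^s$ elements, and for fixed $k$ these sets are pairwise disjoint. The inequality $\tau(\omega,\ell)\le k$ is equivalent to $\lfloor\omega/2^\ell\rfloor<\lfloor k/2^\ell\rfloor$. Hence
\begin{equation}\label{release}
\text{for }\omega\in\Omega_{k,s}\text{ we have }\tau(\omega,\ell)\le k\text{ if and only if }\ell\le s.
\end{equation}

\textbf{Step 1: the detunings.} We choose positive numbers $\delta_{k,\ell}$ ($1\le k\le K$, $0\le\ell<r$), linearly independent over $\Q$. We also choose positive multiples $N_1<\dots<N_{K-1}$ of $K$, and measurable sets $E_1,\dots,E_{K-1}\subset I$ with $\mu(E_k)\le\mu(I)/(10K)$. For $1\le k<K$ we require the following.
\begin{itemize}
\item[(a)] $\delta_{k',\ell}\,\theta^{N_k}R<\eta/2$ whenever $k'>k$.
\item[(b)] Suppose that $x\in I\setminus E_k$, $k_s=1$, $\omega\in\Omega_{k,s}$, and that $Q\subset\T^{s+1}$ is a product of arcs of length $\frac12-2\eta$. Then every residue class modulo $K$ contains at least $2^{-s-3}N_k/K$ integers $n\in[1,N_k]$ for which
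\begin{equation}\label{vector}
\big(\delta_{\tau(\omega,\ell),\ell}\,\theta^nx\big)_{0\le\ell\le s}\in Q.
\end{equation}
\end{itemize}

Suppose that all objects with index less than $k$ have been selected. Choose the $\delta_{k,\ell}$ so that linear independence is preserved, and so small that (a) holds with respect to $N_1,\dots,N_{k-1}$. If $k=K$ we are done.

Otherwise, by \eqref{release} the vectors in \eqref{vector} involve only numbers that have already been chosen. A non-trivial integer combination of their coordinates has the form $\lambda\theta^nx$ with $\lambda\ne0$. Apply (W2) with $\vartheta=\theta^K$, and then (W1). For almost every $x$, the frequency with which these vectors visit a box along a given residue class tends to the volume of the box, uniformly over all boxes. There are finitely many choices of $s$, $\omega$ and the residue class. Thus for a large $N_k$ all these frequencies are within $2^{-r-2}$ of the volumes, outside a set $E_k$ of the required measure. The box $Q$ has volume at least $2^{-s-2}$, and $s\le r-1$, so (b) follows.

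\textbf{Step 2: the combs.} Put $J=N_{K-1}\ge4$. For $1\le j\le2J$ let $\omega(j)\in\{0,\dots,K-1\}$ be the residue of $j$ modulo $K$, and set
\[
d_{j,\ell}=\delta_{\tau(\omega(j),\ell),\ell}\quad(0\le\ell<r),\qquad d_{j,r}=0.
\]
Fix $\varepsilon\in(0,1)$ with $\varepsilon\theta^JR<\min\{\eta/2,1/J\}$. The numbers $\theta^{-1},\dots,\theta^{-2J}$ are linearly independent over $\Q$. By (K), for each $\ell\in\{0,\dots,r\}$ there are arbitrarily large real numbers $\beta_\ell$ for which one can find integers $v_{j,\ell}$ with
\begin{equation}\label{kron}
|v_{j,\ell}-\beta_\ell\theta^{-j}-d_{j,\ell}|<\varepsilon\qquad(1\le j\le2J).
\end{equation}
Given such $\beta_0,\dots,\beta_r$, define the open periodic sets
\[
U_j=\big\{y\in\R:\ (v_{j,\ell}\,y)_{0\le\ell\le r}\in C_{\omega(j)}\times(0,3/J)\big\},\qquad U=\bigcup_{j=1}^{2J}U_j,
\]
where coordinates are taken modulo one.

Let $\mathcal K$ be the set of those $0\le k<K$ which have at least $r/2$ digits equal to one. Then $\#\mathcal K\ge K/2$, so the set
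\[
Q^*=\bigcup_{k\in\mathcal K}C_k'\times[1/J,2/J]\subset\T^{r+1}
\]
has volume $q^*\ge1/(4J)$. Put $W_i(x)=(\beta_\ell\theta^{-i}x)_{0\le\ell\le r}\in\T^{r+1}$ and
\[
G=\{x\in I:\ W_i(x)\in Q^*\text{ for some }1\le i\le J\}.
\]

Now let the $\beta_\ell$ run through admissible values in such a way that $\beta_0\to\infty$ and $\beta_{\ell+1}/\beta_\ell\to\infty$ for every $\ell<r$. If the integers $h_{i,\ell}$ are not all zero, then by transcendence
\[
\Big|\sum_{\ell=0}^r\beta_\ell\sum_{i=1}^Jh_{i,\ell}\theta^{-i}\Big|\to\infty .
\]
Hence (W1) applies to the distribution of $(W_1(x),\dots,W_J(x))$, where $x$ is uniform in $I$. It gives
\[
\frac{\mu(G)}{\mu(I)}\to1-(1-q^*)^J\ge1-e^{-1/4}>\frac15.
\]
Similarly, if the integers $h_\ell$ are not all zero, then $|\sum_\ell h_\ell v_{j,\ell}|\to\infty$ by \eqref{kron}. Therefore $\mu(U_j\cap[0,1])\to3/(JK)$ for every $j$. We fix the $\beta_\ell$ so that
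\[
\mu(G)>\mu(I)/5\qquad\text{and}\qquad\mu(U\cap[0,1])\le7/K.
\]

\textbf{Step 3: counting the visits.} The set $G\setminus\bigcup_kE_k$ has measure greater than $\mu(I)/10$. We show that each of its points $x$ belongs to $X(\theta,U,I,r)$.

Choose $i\le J$ and $k\in\mathcal K$ such that
\[
W_i(x)=(w_0,\dots,w_r)\in C_k'\times[1/J,2/J].
\]
Note that $k\ge1$. For $1\le n\le N_k$ we test the point $\theta^nx$ against the comb $U_j$ with $j=i+n\le2J$. By \eqref{kron},
\begin{equation}\label{lock}
v_{j,\ell}\,\theta^nx\equiv w_\ell+d_{j,\ell}\theta^nx+\varepsilon_{n,\ell}\pmod1,\qquad|\varepsilon_{n,\ell}|<\min\{\eta/2,1/J\}.
\end{equation}
In particular $v_{j,r}\theta^nx\in(0,3/J)$ modulo one.

Fix $s$ with $k_s=1$ and $\omega\in\Omega_{k,s}$, and consider those $n$ for which $\omega(i+n)=\omega$. They form a residue class modulo $K$.

If $s<\ell<r$, the $\ell$th coordinate is still in resonance. Indeed, \eqref{release} and (a) give $|d_{j,\ell}\theta^nx|<\eta/2$. Thus by \eqref{lock} we have $v_{j,\ell}\theta^nx\in H_{k_\ell}=H_{\omega_\ell}$.

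The coordinates $\ell\le s$ drift. Apply (b) to the box $Q=\prod_{\ell\le s}(H'_{\omega_\ell}-w_\ell)$. By \eqref{lock}, for at least $2^{-s-3}N_k/K$ of the $n$ under consideration we have $v_{j,\ell}\theta^nx\in H_{\omega_\ell}$ for all $\ell\le s$. For these $n$ we obtain $\theta^nx\in U_j\subset U$.

Different $\omega$ correspond to different residue classes. Summing over $\omega$ and $s$ we find
\[
A_{N_k}^\theta\chi_U(x)\ge\sum_{s:\,k_s=1}2^s\cdot\frac{2^{-s-3}}K\ge\frac r{16K}.
\]
As $N_k\ge K$, the lemma is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thtr}]
Enlarging $\Theta$, we may suppose that it is dense in $(1,\infty)$. Let $(\theta_p,I_p)_{p\ge1}$ list, each infinitely often, all pairs consisting of an element of $\Theta$ and a non-empty open interval with rational endpoints. Choose integers $r_p>p$ so large that, with $K_p=2^{r_p}$ and $t_p=pK_p/r_p$,
\[
\frac{t_p+\Phi(t_p)}{K_p}\le2^{-p}.
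\]
This is possible since $t_p/K_p=p/r_p$, $\log t_p\le r_p$ and $\Phi(t)=o(t\log t)$. Let $U^{(p)}$ be the set given by Lemma \ref{lemcomb} for $\theta_p$, $I_p$ and $r_p$.

By the Borel--Cantelli lemma, the set $Z$ of points belonging to infinitely many $U^{(p)}$ is of measure zero. Put $f=0$ on $Z$ and $f=\max_pt_p\chi_{U^{(p)}}$ elsewhere. Then
\[
\int_0^1(f+\Phi(f))\le\sum_p\big(t_p+\Phi(t_p)\big)\frac7{K_p}<\infty.
\]

Write $X_p(\theta)=X(\theta,U^{(p)},I_p,r_p)$. Since $U^{(p)}$ is open, so is the set of pairs $(\theta,x)$ with $x\in X_p(\theta)$. By Fatou's lemma the set
\[
O_p=\{\theta>1:\ \mu(X_p(\theta))>\mu(I_p)/10\}
\]
is open, and it contains $\theta_p$. Let $\Theta^*$ consist of those $\theta$ which, for every rational interval $I$, belong to $O_p$ for infinitely many $p$ with $I_p=I$. This is a $G_\delta$ set containing $\Theta$.

Fix $\theta\in\Theta^*$. Almost every $x$ satisfies $\theta^nx\notin Z$ for all $n$. If such an $x$ lies in $X_p(\theta)$, then $A_N^\theta f(x)\ge p/16$ for some $N\ge K_p$. In every rational interval $I$, the points lying in infinitely many $X_p(\theta)$ form a set of measure at least $\mu(I)/10$. Hence the set where $\limsup_N A_N^\theta f=\infty$ has relative measure at least $1/10$ in every rational interval. By the Lebesgue density theorem its complement is of measure zero, which proves \eqref{div}.
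\end{proof}

\section{Rational ratios}\label{secrat}

In this section and the next we work with the block averages
\[
B_{k,m}f(x)=2^{-k}\sum_{n=m2^k+1}^{(m+1)2^k}f(\theta^nx)\qquad(k\ge0,\ m\in\Z).
\]

\begin{lemma}\label{lemblock}
Let $f\ge0$, $x\in\R$ and $c\in[0,\infty)$. If $\lim_kB_{k,m}f(x)=c$ for all sufficiently large $m$, then $A_N^\theta f(x)\to c$.
\end{lemma}

\begin{proof}
Fix a large $M$. The blocks $(m2^k,(m+1)2^k]$ with $M\le m<2M$ and $k\ge0$ partition $(M,\infty)$, and the averages over them tend to $c$. Hence $A_N^\theta f(x)\to c$ as $N$ runs through their endpoints. The ratio of consecutive endpoints is at most $1+1/M$, and $f\ge0$. So all limit points of $A_N^\theta f(x)$ lie between $c/(1+1/M)$ and $c(1+1/M)$. Now let $M\to\infty$.
\end{proof}

\begin{theorem}\label{thrat}
If $\theta>1$ and $\theta^d\in\Q$ for some integer $d\ge1$, then $\theta$ is a Raikov number.
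\end{theorem}

\begin{remark}
The proof compares a forward block with a backward block, as in Hopf's argument for ergodicity. To avoid assuming $f\in L^2$, we apply a bounded convex function to the block averages before estimating their differences.
\end{remark}

\begin{proof}
Splitting the indices $n$ into residue classes modulo $d$, we may assume that $\theta=a/b$, where $a>b\ge1$ are coprime integers. We may also assume that $f$ is a finite non-negative Borel function.

For a function $F$ with a positive rational period let $\M(F)$ be its mean over a period, and put $\|F\|_*=\M(|F|^2)^{1/2}$. Finitely many such functions always have a common rational period. The mean $\M$ is invariant under translations and under the substitution $x\mapsto\theta x$. Set
\[
g_{k,m}=\frac1{1+B_{k,m}f}.
\]

\textbf{Step 1: a square function estimate.} For $u,v\ge1$ we have $u+v\le2uv$, and hence
\[
\frac12\Big(\frac1u+\frac1v\Big)-\frac2{u+v}=\frac{(u-v)^2}{2uv(u+v)}\ge\frac14\Big(\frac1u-\frac1v\Big)^2.
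\]
We use this with $u=1+B_{k,0}f$ and $v=1+B_{k,1}f$, so that $(u+v)/2=1+B_{k+1,0}f$. Since $g_{k,m}(x)=g_{k,0}(\theta^{m2^k}x)$, taking means gives
\[
\tfrac14\|g_{k,0}-g_{k,1}\|_*^2\le\M(g_{k,0})-\M(g_{k+1,0}).
\]
The right side telescopes, and $0\le g_{k,0}\le1$. Moreover, $\|g_{k,m}-g_{k,m+1}\|_*$ does not depend on $m$. By the triangle inequality, for $m\ge0$,
\begin{equation}\label{square}
\sum_{k=0}^\infty\|g_{k,m}-g_{k,-1}\|_*^2\le4(m+1)^2.
\end{equation}

\textbf{Step 2: averaging over integer translates.} Fix $m\ge1$ with $b^{m+1}\le a^m$; this holds for all large $m$. Write $L=2^k$ and $q=b^{(m+1)L}$. For $mL<n\le(m+1)L$ the numbers $\theta^nq$ and $\theta^nqa^{-mL}$ are integers. Thus $g_{k,m}$ has the periods $q$ and $qa^{-mL}$, and the latter is at most one. For $-L<n\le0$ the number $\theta^na^L$ is an integer, so $g_{k,-1}$ has period $a^L$.

Since $a^L$ and $q$ are coprime, we can define
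\[
h_k(x)=\frac1q\sum_{u=0}^{q-1}g_{k,m}(x+u)=\frac1q\sum_{u=0}^{q-1}g_{k,m}(x+ua^L).
\]
The second formula shows that $h_k-g_{k,-1}$ is an average of translates of $g_{k,m}-g_{k,-1}$. Consequently
\[
\|g_{k,m}-h_k\|_*\le2\|g_{k,m}-g_{k,-1}\|_*.
\]
The function $g_{k,m}-h_k$ has the period $qa^{-mL}\le1$. Hence the integral of its square over any interval of length one is at most $2\|g_{k,m}-h_k\|_*^2$. By \eqref{square} these integrals are summable in $k$, and so
\begin{equation}\label{gh}
g_{k,m}-h_k\to0\quad\text{almost everywhere on }\R.
\end{equation}

\textbf{Step 3: the limit of $h_k$.} Let $\Z_b$ be the inverse limit of the groups $\Z/b^n\Z$, with its Haar probability measure. For $u\in\Z_b$ let $u_n\in\{0,\dots,b^n-1\}$ be its residue modulo $b^n$. On $[0,1)\times\Z_b$ define
\[
\xi_n(x,u)=f(\theta^n(x+u_n))\qquad(n\ge1).
\]
For $n\le N$ we have $\xi_n(x,u)=f(\theta^n(x+u_N))$, and $x+u_N$ is uniformly distributed on $[0,b^N)$. So the expectation of a bounded function of $\xi_1,\dots,\xi_N$ is the mean $\M$ of the same function of $f(\theta x),\dots,f(\theta^Nx)$. It follows that $(\xi_n)$ is stationary.

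By Birkhoff's theorem $\frac1N\sum_{n\le N}\xi_n$ converges almost everywhere and in $L^1$. If $f$ is replaced by $e^{2\pi i\nu x}$ with $\nu\ne0$, the $\xi_n$ become orthonormal. Hence the limit is $\int_0^1f$ for trigonometric polynomials, and by approximation in $L^1$ it is $\int_0^1f$ in general. The averages of $\xi_n$ over the blocks $(m2^k,(m+1)2^k]$ have the same almost everywhere limit. By Fubini's theorem and bounded convergence,
\[
h_k(x)=\int_{\Z_b}\Big(1+2^{-k}\sum_{n=m2^k+1}^{(m+1)2^k}\xi_n(x,u)\Big)^{-1}du\ \longrightarrow\ \frac1{1+\int_0^1f}
\]
for almost every $x\in[0,1)$. As $h_k$ has period one, $h_k$ tends to this limit almost everywhere on $\R$.

Together with \eqref{gh}, this shows that $B_{k,m}f\to\int_0^1f$ almost everywhere for all large $m$. Lemma \ref{lemblock} completes the proof.
\end{proof}

\section{Arbitrary ratios}\label{secreg}

\begin{theorem}\label{threg}
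Let $\theta>1$ be any real number. Suppose that $f$ is periodic and square integrable, and that for some $c>1$
\begin{equation}\label{tail}
\|f-S_nf\|_2=O\big((\log\log\log n)^{-c}\big).
\end{equation}
Then \eqref{conv} holds.
\end{theorem}

\begin{remark}
The proof combines the Rademacher--Menshov argument with the minimal norm proof of the mean ergodic theorem. In the nonlinear form due to Wittmann \cite{W}, the latter needs only monotonicity of inner products. We obtain this monotonicity by pairing a function with its Fourier majorant.
\end{remark}

Consider the weight
\[
w(x)=\frac12\Big(\frac{\sin(\pi x/2)}{\pi x/2}\Big)^2,\qquad\widehat w(t)=\int_\R w(x)e^{2\pi itx}\,dx=\max\{1-2|t|,0\}.
\]
It is positive almost everywhere. Let $\|\cdot\|_w$ be the norm of $L^2(\R,w\,dx)$. For a trigonometric polynomial $g=\sum a_\nu e^{2\pi i\nu x}$ we have
\begin{equation}\label{gram}
\langle g(\theta^n\cdot),g(\theta^{n'}\cdot)\rangle_w=\sum_{\nu,\nu'}a_\nu\overline{a_{\nu'}}\,\widehat w(\nu\theta^n-\nu'\theta^{n'}).
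\end{equation}
In particular $\|g(\theta^n\cdot)\|_w=\|g\|_2$ for $n\ge1$. This identity extends to all periodic square integrable $g$.

\begin{lemma}\label{lemmax}
For every $m\ge0$ there is a constant $C_m$ such that, for all integers $T\ge1$ and all periodic square integrable $g$,
\[
\Big\|\max_{T\le k\le T+2^T}|B_{k,m}g|\Big\|_w\le C_mT\|g\|_2.
\]
\end{lemma}

\begin{proof}
We may suppose that $g=\sum a_\nu e^{2\pi i\nu x}$ is a trigonometric polynomial with $\|g\|_2^2=1/2$. Put $g^+=\sum|a_\nu|e^{2\pi i\nu x}$, and consider the unit vectors
\[
Y_n=\big(g(\theta^n\cdot),\,g^+(\theta^n\cdot)\big)\in L^2(w)\oplus L^2(w).
\]
By \eqref{gram},
\[
\operatorname{Re}\langle Y_n,Y_{n'}\rangle=\sum_{\nu,\nu'}\big(\operatorname{Re}(a_\nu\overline{a_{\nu'}})+|a_\nu a_{\nu'}|\big)\,\widehat w(\nu\theta^n-\nu'\theta^{n'}).
\]
The coefficients here are non-negative, and $\widehat w(\theta t)\le\widehat w(t)$. So this quantity does not increase when $n$ and $n'$ are both increased by one. Therefore
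\begin{equation}\label{shift}
\Big\|\sum_n\lambda_nY_{n+s}\Big\|\le\Big\|\sum_n\lambda_nY_n\Big\|\qquad\text{whenever }\lambda_n\ge0\text{ and }s\ge0.
\end{equation}

Let $V_k$ be the average of $Y_n$ over $m2^k<n\le(m+1)2^k$. Its first component is $B_{k,m}g$. Let $\rho_k$ be the least norm of a convex combination of the $Y_n$ with $1\le n\le(m+1)2^k$. Then $1\ge\rho_0\ge\rho_1\ge\dots\ge0$.

Suppose that $k\ge T$. Take a convex combination of norm $\rho_{k-T}$ using only indices up to $(m+1)2^{k-T}$, and average its shifts by $s\in(m2^k,(m+1)2^k]$. The result has norm at most $\rho_{k-T}$ by \eqref{shift}. It differs from $V_k$ by a vector of norm at most $2(m+1)2^{-T}$. Since $\|V_k\|\le1$, we obtain
\[
\|V_k\|^2\le\rho_{k-T}^2+4(m+1)2^{-T}.
\]
If $T\le k\le l$, then $\|(V_k+V_l)/2\|\ge\rho_l$, and the parallelogram law yields
\begin{equation}\label{incr}
\|V_k-V_l\|^2\le4(\rho_{k-T}^2-\rho_l^2)+16(m+1)2^{-T}.
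\end{equation}

Fix $0\le t\le T$ and put $k_i=T+i2^t$ for $0\le i\le2^{T-t}$. An integer belongs to at most $2+T2^{-t}$ of the intervals $[k_i-T,k_{i+1})$. Summing \eqref{incr} we get
\[
\sum_{i=0}^{2^{T-t}-1}\|V_{k_i}-V_{k_{i+1}}\|^2\le4(2+T2^{-t})+16(m+1).
\]
For $T\le k\le T+2^T$, the binary expansion of $k-T$ represents $B_{k,m}g-B_{T,m}g$ as a sum of increments $B_{k_{i+1},m}g-B_{k_i,m}g$, at most one for each $t$. For each $t$ we bound the largest increment pointwise by the square root of the sum of the squares. Thus the norm in the lemma is at most
\[
1+\sum_{t=0}^T\big(4(2+T2^{-t})+16(m+1)\big)^{1/2}=O_m(T).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{threg}]
First we reduce to the case $f\ge0$. By Parseval's formula,
\[
\|f(\cdot+h)-f\|_2\le2\|f-S_nf\|_2+2\pi n|h|\,\|f\|_2
\]
and
\[
\|f-S_nf\|_2^2\le n\int_0^{1/n}\|f(\cdot+h)-f\|_2^2\,dh.
\]
Taking $n=\lfloor|h|^{-1/2}\rfloor$ in the first inequality, we see that \eqref{tail} is equivalent to
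\[
\|f(\cdot+h)-f\|_2=O\big((\log\log\log(1/|h|))^{-c}\big)\qquad(h\to0).
\]
This condition passes to real and imaginary parts, and to positive and negative parts. So we may assume that $f\ge0$. By Lemma \ref{lemblock} it is enough to prove, for each fixed $m\ge0$, that $B_{k,m}f\to\int_0^1f$ almost everywhere.

For $i\ge1$ put $K_i=2^{2^i}$ and $n_i=\lfloor\exp(2^{K_i/2})\rfloor$, and write
\[
f-\int_0^1f=P_i+Q_i,\qquad Q_i=f-S_{n_i}f.
\]
We use this decomposition for $K_i\le k<K_{i+1}=K_i^2$.

By \eqref{tail} we have $\|Q_i\|_2=O(2^{-ci})$. Lemma \ref{lemmax}, with $T=2^{i+1}\le K_i$, gives
\begin{equation}\label{high}
\Big\|\max_{K_i\le k<K_{i+1}}|B_{k,m}Q_i|\Big\|_w=O(2^{(1-c)i}).
\end{equation}

The polynomial $P_i$ has mean zero and degree at most $n_i$. By \eqref{gram}, the functions $P_i(\theta^n\cdot)$ and $P_i(\theta^{n'}\cdot)$, $n,n'\ge1$, are orthogonal in $L^2(w)$ as soon as $\theta^{|n-n'|}\ge n_i+1$. Therefore
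\begin{equation}\label{low}
\sum_{k\ge K_i}\|B_{k,m}P_i\|_w^2\le\sum_{k\ge K_i}2^{-k}\Big(1+\frac{2\log(n_i+1)}{\log\theta}\Big)\|f\|_2^2=O(2^{-K_i/2}).
\end{equation}

The right sides of \eqref{high} and \eqref{low} are summable in $i$. Hence
\[
\max_{K_i\le k<K_{i+1}}\Big|B_{k,m}f-\int_0^1f\Big|\to0\qquad(i\to\infty)
\]
almost everywhere, and the proof is complete.
\end{proof}

\end{document}
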